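\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
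\newcommand{\cP}{\mathcal{P}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Zcl}{Zcl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rigidity without expansion]{Random walks and rigidity on homogeneous spaces without expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real algebraic group, $\Lambda<G$ a discrete subgroup and $\mu$ a compactly supported probability measure generating a group with connected Zariski closure $L$. We prove a rigidity theorem for $\mu$-stationary measures on $G/\Lambda$ that assumes neither expansion nor semisimplicity, only that $\mu$ has no zero Lyapunov exponent on the unipotent radical of $L$. When $G$ is split and simple, the Lyapunov vector is regular and $\mu$ has a positive exponent on $\Lie(L)$, we deduce that an ergodic stationary measure is the Haar measure unless it lifts to the cover defined by a subgroup of $\Lambda$ that is not Zariski dense, or the walk has the eigenvalues of $\Lambda$. This gives uniqueness of the stationary measure for many walks with deterministically contracted directions. The proof runs the drift argument of Benoist--Quint along the centralizer of a unipotent group, with polynomial weights in place of the local limit theorem. In an appendix we show that every algebraic epimorphic subgroup carries an expanding measure, answering a question of Prohaska--Sert--Shi and Weiss.
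\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec;intro}

Let $G$ be a real Lie group, $\Lambda<G$ a discrete subgroup and $X=G/\Lambda$. By Ratner's theorem~\cite{ratner}, the ergodic invariant probability measures of a unipotent flow on $X$ are homogeneous, that is, carried by one orbit of their stabilizer. Those of a diagonalizable element are too numerous to be classified. Subgroups between these two extremes are studied through random walks. Given a probability measure $\mu$ on $G$, a probability measure $\nu$ on $X$ is \emph{$\mu$-stationary} if $\nu=\int g_*\nu\dd\mu(g)$, and \emph{ergodic} if it is extremal among such measures.

Bourgain--Furman--Lindenstrauss--Mozes~\cite{bflm} on tori, and Benoist--Quint~\cite{bq1,bq2} in general, classified stationary measures under semisimplicity assumptions on the Zariski closure of the group generated by $\mu$. Simmons--Weiss~\cite{sw} treated certain walks on parabolic subgroups. Eskin--Lindenstrauss~\cite{el} showed that the relevant property is uniform expansion in the adjoint representation, modulo directions in which the walk is isometric. Building on this, Prohaska--Sert--Shi~\cite{pss} obtained measure rigidity, recurrence and equidistribution for \emph{$H$-expanding} measures. These are the measures on a semisimple subgroup $H$ under which every nonzero vector of every non-trivial irreducible representation of $H$ almost surely grows exponentially. For several classes of expanding walks, rates are now known as well~\cite{bh,bhz}.

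Expansion fails as soon as some tangent direction is contracted by every step. This already happens on $\SL_3(\R)/\SL_3(\Z)$ for
\begin{align}\label{eq;example}
\mu=\tfrac12(\delta_a+\delta_{au}),\qquad a=\diag(3,2,\tfrac16),\qquad u=I+E_{12},
\end{align}
where the elementary matrix $E_{32}$ spans such a direction. The results we know for non-expanding walks concern particular families, such as the $S$-arithmetic walks of Khalil--Luethi--Weiss~\cite{klw} and the walks on affine lattices of Aggarwal--Ghosh~\cite{ag}, or assume a non-integrability property of the stationary measure~\cite{befrh}. The purpose of this paper is to prove rigidity with no expansion hypothesis on $\Lie(G)$.

From now on $G\leqslant\SL_d(\R)$ is the group of real points of an algebraic group, with Lie algebra $\fg$. We call $\mu$ \emph{admissible} if it is compactly supported and the Zariski closure $L$ of the semigroup $\Gamma^+_\mu$ generated by its support is Zariski connected. Such a measure has a \emph{Lyapunov vector} $\lambda\in\Lie(L)$, whose eigenvalues in any representation of $L$ are the Lyapunov exponents of $\mu$; see \S\ref{sec;structure}.

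\begin{de}\label{de;hyperbolic}
An admissible measure is \emph{hyperbolic} if none of its Lyapunov exponents on the Lie algebra of the unipotent radical of $L$ is zero. Its \emph{unstable group} $U\leqslant L$ is the unipotent group whose Lie algebra $\fu$ is the sum of the eigenspaces of $\operatorname{ad}\lambda$ in $\Lie(L)$ with positive eigenvalue.
\end{de}

This condition involves only $\Lie(L)$, and not the embedding of $L$ in $G$. It holds in the following cases, among others.
\begin{itemize}
\item $L$ is reductive. The drift along the center of $L$ is arbitrary.
\item $\mu$ has simple Lyapunov spectrum on $\R^d$. Here $L$ is arbitrary.
\item $L=A\ltimes N$ with $A$ a split torus and $N$ unipotent, and the drift of $\mu$ in $A$ avoids the kernels of the weights of $A$ on $\Lie(N)$. It need not lie in the expanding cone used in~\cite{pss}.
\end{itemize}

Let $B=(\supp\mu)^\N$, $\beta=\mu^{\otimes\N}$, and let $T$ be the shift on $B$. A stationary measure $\nu$ is the average of its \emph{limit measures} $\nu_b=\lim_n(b_1\dotsm b_n)_*\nu$. Let $Z$ be the centralizer of $\lambda$ in $L$ and $Q=ZU$. For hyperbolic $\mu$ we construct in \S\ref{sec;boundary} a map $s\colon B\to L$ with $b_1s(Tb)Q=s(b)Q$. If $F\leqslant G$ is normalized by $Q$, we write $F_b=s(b)Fs(b)^{-1}$.

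\subsection{Measure rigidity}
Our first result holds for all $G$ and $\Lambda$. We write $C_G(\cdot)$ for centralizers.

\begin{thm}\label{thm;rigidity}
Let $\Lambda$ be a discrete subgroup of a real algebraic group $G$, let $\mu$ be hyperbolic, and let $\nu$ be an ergodic $\mu$-stationary probability measure on $G/\Lambda$. Then at least one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There are a homogeneous probability measure $\nu_0$, whose stabilizer $S$ contains a non-trivial unipotent one-parameter subgroup, and a $\mu$-stationary probability measure $\eta_0$ on $G/S$ such that
\[
\nu=\int_{G/S}g_*\nu_0\dd\eta_0(g).
\]
\item For $\beta$-a.e.\ $b$, the measure $\nu_b$ is carried by finitely many orbits of $C_G(U)_b$.
\end{enumerate}
\end{thm}

Alternative (a) is of the same form as in~\cite[Theorem~1.7]{el}, from which the classification in~\cite{pss} is derived. Our theorem does not contain that result, which needs only a first moment and allows zero exponents on the unipotent radical.

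Alternative (b) is vacuous when $U$ is trivial, and this is unavoidable. In that case $Q=Z$, and every $Z$-invariant probability measure $\nu_0$ gives the stationary measure $\int s(b)_*\nu_0\dd\beta(b)$. Since $Z$ may be a one-dimensional torus, no rigidity is possible.

\subsection{Simple groups}
When $G$ is simple, a single positive exponent on $\Lie(L)$ is enough to obtain algebraic conclusions from both alternatives.

\begin{thm}\label{thm;simple}
Suppose in addition that $G$ is connected, that $\fg$ is simple and that $U$ is non-trivial. Then at least one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The measure $\nu$ is $G$-invariant.
\item The measure $\nu$ is the image of a $\mu$-stationary probability measure on $G/\Delta$, for a subgroup $\Delta\leqslant\Lambda$ that is not Zariski dense in $G$. The Zariski closure of $\Delta$ contains a conjugate of $\exp(\R\lambda)U$.
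\item For $\beta$-a.e.\ $b$, the measure $\nu_b$ is carried by finitely many orbits of $C_G(\exp(\R\lambda)U)_b$.
\end{enumerate}
If $G$ is $\R$-split and $\lambda$ is regular in $\fg$, then \textup{(iii)} can be replaced by:
\begin{enumerate}
\item[\textup{(iii$'$)}] There is $J\in\N$ such that almost every $\nu_b$ is uniform on $J$ points. For every $g\in\Gamma_\mu^+$, the characteristic polynomial of $g^{J!}$ lies in the closure of the set of characteristic polynomials of elements of $\Lambda$.
\end{enumerate}
\end{thm}

For $G=\SL_d(\R)$, regularity of $\lambda$ means simplicity of the Lyapunov spectrum. If moreover $\Lambda=\SL_d(\Z)$, then (iii$'$) forces all eigenvalues of all elements of $\Gamma^+_\mu$ to be algebraic integers.

\begin{rem}\label{rem;pisot}
Exceptions of this kind occur, for the reason that Pisot numbers are exceptional for Bernoulli convolutions. Let $\gamma\in\SL_2(\Z)$ have trace larger than $2$, and write a nonzero vector of $\Z^2$ as $v^+-v^-$ along the expanding and contracting eigenlines of $\gamma$. Let $\mu$ be uniform on the affine maps $x\mapsto\gamma x$ and $x\mapsto\gamma x+v^+$, viewed in $\SL_3(\R)$. Then $U=\R v^+$. On the torus $\R^2/\Z^2\subset\SL_3(\R)/\SL_3(\Z)$, translation by $v^+$ equals translation by $v^-$. So the walk preserves and contracts the stable line through $0$, which therefore carries a non-invariant stationary measure. It satisfies (ii) and (iii$'$).

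We do not classify the measures in (iii) and (iii$'$). In particular, we do not know whether (iii$'$) implies that $\nu$ is finitely supported or satisfies (ii).
\end{rem}

\subsection{Uniqueness and equidistribution}
The alternatives (ii) and (iii$'$) can often be excluded by inspecting $\mu$.

\begin{cor}\label{cor;unique}
Let $d$ be prime and let $\mu$ be an admissible measure on $G=\SL_d(\R)$ with simple Lyapunov spectrum $\lambda_1>\dots>\lambda_d$ and non-trivial unstable group. Suppose that some element of $\Gamma^+_\mu$ has an eigenvalue that is not an algebraic integer.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\Lambda$ be the group of norm one units in an order of a central division algebra of degree $d$ over $\Q$ that splits over $\R$. Then the Haar measure $m_X$ is the only $\mu$-stationary probability measure on $X$. For every $x\in X$ and $\beta$-a.e.\ $b$,
\[
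\frac1n\sum_{k=1}^{n}\delta_{b_k\dotsm b_1x}\longrightarrow m_X.
\]
In particular, every orbit of the semigroup $\Gamma^+_\mu$ is dense.
\item Let $\Lambda=\SL_d(\Z)$ and suppose that $\lambda_1,\dots,\lambda_{d-1}$ are linearly independent over $\Q$. Then $m_X$ is the only $\mu$-stationary probability measure on $X$. For every $x\in X$ and $\beta$-a.e.\ $b$, every weak* limit of the averages above is a multiple of $m_X$.
\end{enumerate}
\end{cor}

Both parts apply to the measure \eqref{eq;example}. They also apply to walks on the non-algebraic epimorphic subgroup of $\SL_3(\R)$ that is shown in~\cite[\S3.3]{pss} to carry no expanding measure.

\subsection{Epimorphic subgroups}
A subgroup $F\leqslant H$ is \emph{epimorphic} if, in every representation of $H$, each $F$-fixed vector is $H$-fixed. The group generated by an $H$-expanding measure is epimorphic. The converse for algebraic subgroups is asked in~\cite[\S3.3]{pss}, where the question is also attributed to Weiss. We answer it in Appendix~\ref{app;epi}, which is independent of the rest of the paper.

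\begin{thm}\label{thm;weiss}
Let $H$ be a Zariski connected semisimple real algebraic group without compact factors. Every algebraic epimorphic subgroup of $H$ supports a compactly supported $H^\circ$-expanding probability measure.
\end{thm}

\subsection{About the proofs}
We use the exponential drift of Benoist--Quint~\cite{bq1,bq2}. Two nearby typical points of $\nu_b$ are moved by resampling the first $n$ letters of $b$, and a reverse martingale keeps them typical. We change this scheme in two ways.

First, we do not ask that the random walk expand the displacement between the two points. In a suitable frame, resampling acts by a bounded element times a large element of $U$. It therefore enlarges every displacement that is not fixed by $U$, even one that the walk contracts, and the result points in a direction commuting with $U$. This is Ratner's shearing, used as in Lindenstrauss' low entropy method~\cite{lindenstrauss}.

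Second, the resampling must keep the Iwasawa cocycle nearly constant. Benoist--Quint condition it to lie in a window, and analyze the conditioned walk with a local limit theorem. We weight it by a polynomially decaying density instead. Large deviation estimates then suffice, and the unipotent radical causes little extra work (\S\ref{sec;fibers}).

Theorem~\ref{thm;rigidity} is proved in \S\ref{sec;rigidity}. The arithmetic conclusion (iii$'$) comes from a second use of the drift, for two points with different pasts (\S\ref{sec;arithmetic}).

\section{Hyperbolic measures: Basic properties}\label{sec;basic}

Throughout, $\mu$ is hyperbolic. Replacing $\mu$ by $\frac12(\mu+\delta_e)$ halves $\lambda$, and changes neither $L$, $U$, the stationary measures, nor the joint law of $\nu_b$ and $s(b)Q$. We may thus assume that $e\in\supp\mu$. Positive constants $c,C$ may change from line to line, and $\asymp$ means equality up to such factors. We write $gv$ for the action of $g$ in a representation, including the adjoint one.

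\subsection{The reductive quotient}\label{sec;structure}
Let $L=R\ltimes N$ be a Levi decomposition and $R=KAN_R$ an Iwasawa decomposition. Put $\fa=\Lie(A)$, let $M$ be the centralizer of $A$ in $K$, and let $\cP=R/MAN_R$, with base point $\eta_*$. The Cartan projection $\kappa$ and the Iwasawa cocycle $\sigma$ extend to $L$ through $R$:
\[
g\in Ke^{\kappa(g)}KN,\qquad gk\in Ke^{\sigma(g,k\eta_*)}N_RN\quad(k\in K).
\]
We use the following facts from~\cite[Chapters 6, 8, 10, 13 and 14]{bqbook}.
\begin{enumerate}[label=(F\arabic*)]
\item The vector $\kappa(g)-\sigma(g,\eta)$ is a non-negative combination of simple coroots, and $\norm{\kappa(gh)-\kappa(g)}\le\norm{\kappa(h)}$.
\item There is a Borel map $\eta\colon B\to\cP$ with $\eta(b)=b_1\eta(Tb)$ a.s. The Lyapunov vector $\lambda=\int\sigma(b_1,\eta(Tb))\dd\beta(b)$ is positive on the positive roots of $R$. For each $\eta\in\cP$, almost surely
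\[
\sup_n\norm{\kappa(b_n\dotsm b_1)-\sigma(b_n\dotsm b_1,\eta)}<\infty .
\]
\item Let $V$ be a representation of $L$, $\lambda_V$ the largest eigenvalue of $\lambda$ on $V$, and $\eps>0$. Then $\mu^{*i}\{g:\norm{g}_V>e^{(\lambda_V+\eps)i}\}\le Ce^{-ci}$. If $V$ is irreducible and proximal, then uniformly over unit vectors $v\in V$ and $f\in V^*$,
\[
\mu^{*i}\{g:|f(gv)|<e^{(\lambda_V-\eps)i}\}\le Ce^{-ci}.
\]
\end{enumerate}

By hyperbolicity $N=N^-N^+$, where $N^\pm$ correspond to the positive and negative eigenvalues of $\operatorname{ad}\lambda$ on $\Lie(N)$. Thus
\[
Z=MA,\qquad U=N_RN^+,\qquad ZN_RN=N^-Q,\qquad N^-\cap Q=\{e\}.
\]

\subsection{A proximal representation}
Let $d_1<d_2<\dots$ be the dimensions of the flag of $\R^d$ obtained by summing the eigenspaces of $\lambda$ in decreasing order. On $W=\bigotimes_i\bigwedge^{d_i}\R^d$ the top eigenvalue of $\lambda$ is simple. Let $e_+$ be a corresponding eigenvector, $\chi$ its $A$-weight and $e_+^*$ the dual eigen-covector. The stabilizer of $\R e_+$ in $L$ is $Q$. The orbit maps $N^-\to N^-e_+$ and $U\to e_+^*U$ are injective, so they are closed embeddings with polynomial inverses.

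Let $W_-$ be the largest submodule of $W$ contained in $\ker e_+^*$. A nonzero submodule of $W/W_-$ is not killed by $e_+^*$, so it contains $e_+$. Hence $e_+$ generates an irreducible submodule $W_0$ of $W/W_-$, on which $N$ acts trivially. Put $W_+=(W/W_-)/W_0$. All eigenvalues of $\lambda$ on $W_-$ and $W_+$ are smaller than $\chi(\lambda)$.

The representation $W_0$ is proximal with highest weight $\chi$. This weight is regular, because the stabilizer of $\R e_+$ in $R$ is a minimal parabolic subgroup. For $\eta=k\eta_*$ put $e_\eta=\pm ke_+\in W_0$. For a suitable Euclidean norm, $\norm{g}_{W_0}=e^{\chi(\kappa(g))}$ and $\norm{ge_\eta}=e^{\chi(\sigma(g,\eta))}$. So (F1) gives
\begin{align}\label{eq;defect}
\norm{\kappa(g)-\sigma(g,\eta)}\le C\log\frac{\norm{g}_{W_0}}{\norm{ge_\eta}}.
\end{align}

\subsection{The boundary map}\label{sec;boundary}
Write $w_n=w_n(b)=b_1\dotsm b_n$ and $\sigma_n(b)=\sigma(w_n,\eta(T^nb))$. Choose a Borel map $k\colon B\to K$ with $k(b)\eta_*=\eta(b)$.

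\begin{lem}\label{lem;boundary}
There is a Borel map $\mathsf n\colon B\to N^-$ such that, with $s(b)=k(b)\mathsf n(b)$, for a.e.\ $b$ and all $n$,
\begin{align}\label{eq;cocycle}
p_n(b)\coloneqq s(b)^{-1}w_n\,s(T^nb)\in Me^{\sigma_n(b)}U.
\end{align}
Moreover, almost surely $\sigma_n(b)/n\to\lambda$ and $\frac1n\log\norm{s(T^nb)}\to0$.
\end{lem}

\begin{proof}
The element $q(b)=k(b)^{-1}b_1k(Tb)$ is bounded and lies in $N^-Me^{\sigma_1(b)}U$. The formula $y\mapsto q(b)y/e_+^*(q(b)e_+)$ defines an affine map of $e_++W_-$ that preserves the closed set $Ne_+=N^-e_+$. By Birkhoff's theorem $\sigma_n/n\to\lambda$. So the linear parts of these maps have a negative top Lyapunov exponent.

It follows that the images of $e_+$ under the compositions along $b,Tb,\dots,T^{n-1}b$ converge almost surely. The limit has the form $\mathsf n(b)e_+$ with $\mathsf n(b)\in N^-$. By construction $p_1(b)$ stabilizes $\R e_+$, and its image in $R$ is that of $q(b)$. This proves \eqref{eq;cocycle}.

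The function $f(b)=\log(1+\norm{\mathsf n(b)e_+})$ has $f\circ T-f$ bounded. Thus $f(T^nb)/n$ converges almost surely, and the limit is $0$ because $f\circ T^n$ has the law of $f$. Since $\mathsf n(b)$ is polynomial in $\mathsf n(b)e_+$, the last claim follows.
\end{proof}

\subsection{Adapted norms}
Fix a compact neighborhood $O$ of the identity in $L$. Let $V$ be a representation of $L$. Its matrix coefficients span a finite-dimensional space, and $O$ is Zariski dense in $L$. Hence, for every compact $O'\subset L$,
\begin{align}\label{eq;sup}
\sup_{l\in O'}\norm{\Psi lv}\le C\sup_{l\in O}\norm{\Psi lv}\qquad(\Psi\in\operatorname{End}(V),\ v\in V).
\end{align}
For $\tau\in\fa$ define a norm on $V$ by
\[
\norm{v}_\tau=\sup_{l\in O}\norm{e^\tau lv}.
\]
By \eqref{eq;sup}, $\norm{gv}_\tau\asymp\norm v_\tau$ for $g$ in a compact subset of $L$, uniformly in $\tau$. For the same reason $\norm{Yv}_\tau\le C\norm Y\norm v_\tau$ for $Y\in\Lie(L)$.

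\section{Weighted fibers}\label{sec;fibers}

In this section we define the resampling procedure and determine its effect on a vector.

\subsection{Regular words}
We use the same letter for a word $w\in(\supp\mu)^n$ and for its product. For $1\le i\le n$ write $w=w_i'w_i''$, where $w_i''$ consists of the last $i$ letters. Fix $\eps_1>0$ such that the eigenvalues of $\lambda$ on $W_+$ are smaller than $\chi(\lambda)-3\eps_1$. We call $i$ \emph{good} for $(w,\eta)$ if
\[
\norm{w_i''}_{W_+}\le e^{(\chi(\lambda)-2\eps_1)i}\qquad\text{and}\qquad\norm{we_\eta}\ge e^{(\chi(\lambda)-\eps_1)i}\norm{w_i'}_{W_0}.
\]
Let $I=I(w,\eta)\in\{1,\dots,n+1\}$ be the least integer such that every $i$ with $I\le i\le n$ is good.

\begin{lem}\label{lem;words}
The following hold uniformly in $n$ and $\eta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Given $w_i'$, the $\mu^{\otimes i}$-probability that $i$ is not good is at most $Ce^{-ci}$.
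\item $\norm{\kappa(w)-\sigma(w,\eta)}\le CI$.
\item If $\eta=k\eta_*$ and $w\eta=k'\eta_*$ with $k,k'\in K$, then $w=k'n^-zuk^{-1}$. Here $n^-\in N^-$, $z\in Me^{\sigma(w,\eta)}$, and $u$ lies in a compact subset of $U$ depending only on $I$.
\end{enumerate}
\end{lem}

\begin{proof}
There is a unit covector $f$, depending on $w_i'$, such that $\norm{w_i'v}\ge\norm{w_i'}_{W_0}|f(v)|$ for all $v\in W_0$. So (i) follows from (F3).

We have $\norm w_{W_0}\le C^I\norm{we_\eta}$. Indeed, if $I\le n$ this follows from the goodness of $I$, and otherwise it is trivial. Now (ii) follows from \eqref{eq;defect}.

The action on $W/W_-$ is block triangular with diagonal blocks $W_0$ and $W_+$. Expanding the off-diagonal block of the product gives
\[
\norm w_{W/W_-}\le C\norm w_{W_0}+C\sum_{i=1}^n\norm{w_i'}_{W_0}\norm{w_i''}_{W_+}.
\]
A term with $i\ge I$ is at most $e^{-\eps_1i}\norm{we_\eta}$, and a term with $i<I$ is at most $C^I\norm w_{W_0}$. Hence $\norm w_{W/W_-}\le C^Ie^{\chi(\sigma(w,\eta))}$.

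The decomposition in (iii) exists because $k'^{-1}wk\in N^-Me^{\sigma(w,\eta)}U$. As $e_+^*k'^{-1}wk=\pm e^{\chi(\sigma(w,\eta))}e_+^*u$ and $e_+^*$ vanishes on $W_-$, we get $\norm{e_+^*u}\le C^I$. This bounds $u$.
\end{proof}

\subsection{Polynomial weights}
Let $q=\dim\fa+1$ and let $\varphi$ be the probability density on $\fa$ proportional to $(1+\norm t)^{-q}$. We use only the inequality
\begin{align}\label{eq;harnack}
\varphi(t+t')\le(1+\norm{t'})^q\varphi(t).
\end{align}
Define probability measures on words of length $n$ by
\[
\dd\Pb^n_{t,\eta}\propto\varphi(t+\sigma(w,\eta))\dd\mu^{\otimes n}(w),\qquad\dd\Pb^n_t\propto\varphi(t+\kappa(w))\dd\mu^{\otimes n}(w).
\]

\begin{lem}\label{lem;weights}
The following hold uniformly in $n,t,\eta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Pb^n_{t,\eta}\{I(w,\eta)>j\}\le Ce^{-cj}$.
\item If $\norm{t-t'}\le D$, then $\Pb^n_{t,\eta}(\cE)\le C_D\,\Pb^n_{t',\eta'}(\cE)^{1/4}$ for every event $\cE$ and every $\eta'$.
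\item Let $V$ be a representation of $L$. For $n$ large, uniformly in $v\in V$,
\[
\Pb^n_{t,\eta}\Bigl\{\norm{wv}\ge c\sup_{l\in O}\norm{wlv}\Bigr\}\ge c.
\]
\end{enumerate}
\end{lem}

\begin{proof}
By (F1) and \eqref{eq;harnack}, $\varphi(t+\kappa(w))$ and $\varphi(t+\kappa(w_i'))$ differ by a factor of at most $(Ci)^q$. So under $\Pb^n_t$, the conditional law of the last $i$ letters given the others has a density between $(Ci)^{-2q}$ and $(Ci)^{2q}$ with respect to $\mu^{\otimes i}$. Lemma~\ref{lem;words}(i) then gives
\begin{align}\label{eq;tail}
\Pb^n_t\{I>j\}\le\sum_{i\ge j}(Ci)^{2q}Ce^{-ci}\le Ce^{-cj/2}.
\end{align}

Let $f=\varphi(t+\sigma(w,\eta))/\varphi(t+\kappa(w))$, and let $\Ex$ denote expectation under $\Pb^n_t$. By Lemma~\ref{lem;words}(ii), $f^{\pm1}\le(CI)^q$. So $\Ex f^{\pm2}\le C$ by \eqref{eq;tail}, and in particular $\Ex f\asymp1$. Since $\Pb^n_{t,\eta}(\cE)=\Ex(f1_\cE)/\Ex f$, the Cauchy--Schwarz inequality gives
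\begin{align}\label{eq;equivalent}
\Pb^n_{t,\eta}(\cE)\le C\,\Pb^n_t(\cE)^{1/2},\qquad\Pb^n_t(\cE)\le\Ex(f1_\cE)^{1/2}\Ex(f^{-1})^{1/2}\le C\,\Pb^n_{t,\eta}(\cE)^{1/2}.
\end{align}
This proves (i). It also proves (ii), because $\Pb^n_t\le(1+D)^{2q}\Pb^n_{t'}$.

For (iii), note that the sets $\supp\mu^{*\ell}$ increase to a Zariski dense subset of $L$. So for some $\ell$, no nonzero matrix coefficient of $V$ vanishes on $\supp\mu^{*\ell}$. By equivalence of norms,
\[
\int\norm{\Psi gv}^2\dd\mu^{*\ell}(g)\asymp\sup_{l\in O}\norm{\Psi lv}^2\qquad(\Psi\in\operatorname{End}(V),\ v\in V).
\]
By \eqref{eq;sup}, the integrand is at most a constant times the right-hand side. Hence, with $\mu^{*\ell}$-probability at least $c$,
\[
\norm{\Psi gv}\ge c\sup_{l\in O}\norm{\Psi lv}\asymp\sup_{l\in O}\norm{\Psi glv}.
\]
Take $\Psi=w_\ell'$. The density bound at the start of the proof gives (iii) for $\Pb^n_t$, and \eqref{eq;equivalent} transfers it to $\Pb^n_{t,\eta}$.
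\end{proof}

\subsection{Resampling}
Endow $\Omega=B\times\fa$ with the probability measure $\beta\otimes\varphi(t)\dd t$. For $\omega=(b,t)$ put $t_n=t-\sigma_n(b)$. The maps $\omega\mapsto(T^nb,t_n)$ generate a decreasing sequence of $\sigma$-algebras. The fiber through $\omega$ of the $n$th map consists of the points
\[
\omega_w=(b_w,t_w)=\bigl(wT^nb,\ t_n+\sigma(w,\eta(T^nb))\bigr),\qquad w\in(\supp\mu)^n.
\]
By Fubini's theorem, the conditional law of $w$ is $\Pb_{n,\omega}\coloneqq\Pb^n_{t_n,\eta(T^nb)}$. Put
\[
h_w=w\,w_n(b)^{-1},\qquad\tilde h_w=s(b_w)^{-1}h_w\,s(b).
\]
Whenever \eqref{eq;cocycle} holds at $b$ and $b_w$, we have
\begin{align}\label{eq;move}
\tilde h_w=p_n(b_w)p_n(b)^{-1}\in Me^{t_w-t}U.
\end{align}

We call a compact set $\cK\subset\Omega$ \emph{uniform} if the following hold on $\cK$: the map $s$ is continuous, the equivariance of $\eta$ and \eqref{eq;cocycle} hold for all $n$, both limits in Lemma~\ref{lem;boundary} are uniform, and each sequence $s(T^nb)$ has a bounded subsequence. By the theorems of Lusin, Egorov and Poincar\'e, there are uniform sets of measure arbitrarily close to $1$.

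For $v$ in a representation of $L$, define
\[
\sr_n(v)=\sr_n^\omega(v)=\norm{w_n(b)^{-1}v}_{-t_n}.
\]
Since $\mu$ has compact support,
\begin{align}\label{eq;steps}
\sr_{n+1}(v)\asymp\sr_n(v),\qquad\text{and}\qquad\sr_0(v)\asymp\norm v\quad\text{for }\omega\in\cK.
\end{align}

\begin{prop}\label{prop;move}
For every representation $V$ of $L$ there is $c_0>0$ with the following property. For every uniform set $\cK$ there are $C,n_0$ and a sequence $\eps_n\to0$ such that, for $\omega\in\cK$, $n\ge n_0$ and $v\in V$, there is a set $\cE$ of words with $\Pb_{n,\omega}(\cE)\ge c_0$ satisfying the following. If $w\in\cE$ and $\omega_w\in\cK$, then $v_w=s(b_w)^{-1}h_wv$ satisfies
\[
C^{-1}\sr_n(v)\le\norm{v_w}\le C\sr_n(v)\qquad\text{and}\qquad\norm{Yv_w}\le\eps_n\norm Y\norm{v_w}\quad(Y\in\fu).
\]
\end{prop}

It is essential that $c_0$ does not depend on $\cK$.

\begin{proof}
Put $v'=w_n(b)^{-1}v$ and $\eta=\eta(T^nb)$. Let $\cE$ be the event in Lemma~\ref{lem;weights}(iii) for $v'$, intersected with $\{I(w,\eta)\le j\}$. For a suitable fixed $j$ it has probability at least some $c_0>0$.

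Let $w\in\cE$ with $\omega_w\in\cK$. Write $w=k'n^-zuk^{-1}$ as in Lemma~\ref{lem;words}(iii), with $k=k(T^nb)$ and $k'=k(b_w)$. Then $u$ is bounded, and $z\in Me^{t_w-t_n}$ with $t_w-t_n=n\lambda+o(n)$. Write $u\,\mathsf n(T^nb)=n_1u_1$ with $n_1\in N^-$ and $u_1\in U$. The element $n_1$ is polynomial in $u$ and $\mathsf n(T^nb)$, so it has size $e^{o(n)}$. Hence $\zeta=zn_1z^{-1}$ tends to the identity, uniformly. We have
\[
w\,s(T^nb)=k'(n^-\zeta)\,zu_1.
\]
By \eqref{eq;cocycle} at $b_w$, and since $N^-\cap Q$ is trivial, this forces $s(b_w)=k'n^-\zeta$. Therefore
\[
w=s(b_w)\,\zeta^{-1}z\,uk^{-1}.
\]

The factors $s(b_w)\zeta^{-1}ze^{t_n}$ and $uk^{-1}$ stay in a compact subset of $L$. So $\sup_{l\in O}\norm{wlv'}\asymp\norm{v'}_{-t_n}=\sr_n(v)$. By the choice of $\cE$, the same holds for $\norm{wv'}\asymp\norm{v_w}$.

Finally, $\zeta v_w=zuk^{-1}v'$. For $Y\in\fu$,
\[
\norm{Y\zeta v_w}=\norm{z\,(\Ad(z^{-1})Y)\,uk^{-1}v'}\le C\norm{\Ad(z^{-1})Y}\,\sr_n(v)\le Ce^{-cn}\norm Y\,\sr_n(v).
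\]
Since $\zeta\to e$, the second estimate follows.
\end{proof}

The next lemma takes the place of expansion.

\begin{lem}\label{lem;unbounded}
Let $\omega$ belong to a uniform set. If $\tilde v=s(b)^{-1}v$ is not fixed by $U$, then $\sr_n(v)$ is unbounded.
\end{lem}

\begin{proof}
Write $p_n(b)^{-1}=z_n^{-1}u_n$ with $z_n\in Me^{\sigma_n(b)}$ and $u_n\in U$. Then $w_n^{-1}v=s(T^nb)z_n^{-1}u_n\tilde v$. Along a subsequence on which $s(T^nb)$ is bounded,
\[
\sr_n(v)\ge c\sup_{u\in O\cap U}\norm{z_nuz_n^{-1}\,u_n\tilde v}.
\]
The sets $z_n(O\cap U)z_n^{-1}$ exhaust $U$. If $\sr_n(v)$ were bounded, then $u_n\tilde v$ would have a limit point with bounded $U$-orbit, that is, a $U$-fixed limit point. Orbits of unipotent groups in linear representations are closed, so $\tilde v$ itself would be fixed.
\end{proof}

\section{Measure rigidity}\label{sec;rigidity}

Let $\nu$ be an ergodic stationary measure on $X$. Its limit measures satisfy $\nu_b=(b_1)_*\nu_{Tb}$, and the map $(b,x)\mapsto(Tb,b_1^{-1}x)$ preserves $\int\delta_b\otimes\nu_b\dd\beta(b)$ and is ergodic~\cite[Chapter~2]{bqbook}. We mostly use the coordinate $y=s(b)^{-1}x$. In it, the limit measures become $\tilde\nu_b=s(b)^{-1}_*\nu_b$, and the map becomes
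\[
\tilde T(b,y)=(Tb,p_1(b)^{-1}y).
\]

Endow $\Omega\times X$ with the measure $\dd\beta(b)\,\varphi(t)\dd t\dd\tilde\nu_b(y)$. Conditionally on $(\tilde T^n(b,y),t_n)$, the point $(\omega,y)$ is distributed as $(\omega_w,\tilde h_wy)$, where $w$ has law $\Pb_{n,\omega}$. Doob's maximal inequality for reverse martingales gives the following.

\begin{lem}\label{lem;doob}
Let $\cC\subset\Omega\times X$ have measure larger than $1-\eps^2$. Let $\cC'$ be the set of $(\omega,y)\in\cC$ such that
\[
\Pb_{n,\omega}\{w:(\omega_w,\tilde h_wy)\notin\cC\}\le\eps\qquad\text{for all }n.
\]
Then $\cC'$ has measure at least $1-2\eps$. The same holds on $\Omega$ alone.\qed
\end{lem}

\subsection{Leafwise measures}
Let $\fg^U$ be the space of $U$-fixed vectors in $\fg$, and put $\fe=\fg^U\cap[\fu,\fg]$. This is an ideal of $\fg^U$, normalized by $Q$. If $v\in\fe$, then every power $v^j$ commutes with $\fu$, and $v\in[\fu,\fg]$. So $\tr(v^{j+1})=0$ for all $j\ge0$, and $v$ is nilpotent. Thus $E=\exp\fe$ is a unipotent group, normalized by $Q$ and centralized by $U$.

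Let $\varsigma(b,y)$ be the leafwise measure of $\tilde\nu_b$ along $E$ at $y$; see~\cite[\S4]{bq1} and~\cite[\S6]{pisa}. It is a Radon measure on $E$, defined up to a scalar, which describes $\tilde\nu_b$ along the orbit map $e\mapsto ey$. We normalize it by a fixed bump function at the identity. On a conull set the following hold.
\begin{enumerate}[label=(L\arabic*)]
\item The identity lies in the support of $\varsigma(b,y)$. If $(b,y)$ and $(b,ey)$ are both in the conull set, then the right translate $\varsigma(b,ey)e$ is proportional to $\varsigma(b,y)$.
\item For all $n$, the measure $\varsigma(b,y)$ is proportional to the image of $\varsigma(\tilde T^n(b,y))$ under conjugation by $p_n(b)$.
\end{enumerate}
Let $E(b,y)$ be the identity component of the closed group of all $e\in E$ with $\varsigma(b,y)e\propto\varsigma(b,y)$. By (L2) and ergodicity, its dimension is almost surely constant. Theorem~\ref{thm;rigidity} follows from the next two propositions.

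\subsection{The drift}

\begin{prop}\label{prop;drift}
If $E(b,y)$ is almost surely trivial, then Theorem~\textup{\ref{thm;rigidity}(b)} holds.
\end{prop}

\begin{proof}
Let $c_0$ be given by Proposition~\ref{prop;move} for $V=\fg$, and fix $\eps<c_0/3$. Choose $r>0$ and a compact set $\cC\subset\Omega\times X$ of measure larger than $1-\eps^2$ such that:
\begin{itemize}
\item $\cC$ projects into a uniform set $\cK$;
\item on $\cC$ the map $\varsigma$ is continuous and (L1), (L2) hold;
\item at no point of $\cC$ is $\varsigma\exp(v)\propto\varsigma$ for a vector $v\in\fe$ with $0<\norm v\le r$.
\end{itemize}
Let $\cC'$ be as in Lemma~\ref{lem;doob}. We claim that there is $\delta>0$ such that
\begin{align}\label{eq;claim}
(\omega,y),\ (\omega,\exp(v)y)\in\cC',\quad\norm v<\delta\qquad\Longrightarrow\qquad v\in\fg^U.
\end{align}

Suppose not. Take a sequence of such triples $(\omega,y,v)$ with $v\notin\fg^U$ and $v\to0$, and write $y'=\exp(v)y$. Fix a small $\rho>0$. By Lemma~\ref{lem;unbounded} there is a first $n$ with $\sr_n(s(b)v)\ge\rho$. By \eqref{eq;steps} we have $\sr_n(s(b)v)\le C\rho$, and $n\to\infty$ along the sequence.

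Let $\cE$ be the set given by Proposition~\ref{prop;move} for the vector $s(b)v$. Since $2\eps<c_0$, there is $w\in\cE$ such that $(\omega_w,\tilde h_wy)$ and $(\omega_w,\tilde h_wy')$ both lie in $\cC$. These two points differ by $\exp(v_w)$, where $v_w=\tilde h_wv$, and
\[
\rho/C\le\norm{v_w}\le C\rho,\qquad[Y,v_w]\to0\quad(Y\in\fu).
\]
By \eqref{eq;move}, $\tilde h_w=zu$ with $u\in U$ and $z$ in a compact subset of $Z$. So $v_w\in zv+[\fu,\fg]$, and $zv\to0$. Passing to a subsequence, $v_w$ converges to a vector $v_\infty\in\fe$ with $\rho/C\le\norm{v_\infty}\le C\rho$. The constant $C$ does not depend on $\rho$, so we may arrange that $C\rho\le r$.

We may also assume that $z$ converges, that $(\omega,y)$ and $(\omega,y')$ converge to a common point of $\cC$, and that $(\omega_w,\tilde h_wy)$ converges to $(\omega_\infty,y_\infty)\in\cC$. Then $(\omega_\infty,\exp(v_\infty)y_\infty)\in\cC$ too. As $U$ centralizes $E$, property (L2) shows that $\varsigma(b_w,\tilde h_wy)$ and $\varsigma(b_w,\tilde h_wy')$ are proportional to the images of $\varsigma(b,y)$ and $\varsigma(b,y')$ under conjugation by the same element $z$. By continuity,
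\[
\varsigma(b_\infty,y_\infty)=\varsigma(b_\infty,\exp(v_\infty)y_\infty).
\]
By (L1), this measure is proportional to its right translate by $\exp(v_\infty)$. That contradicts the choice of $r$ and proves \eqref{eq;claim}.

Countably many small balls cover $X$. So \eqref{eq;claim} shows that $\tilde\nu_b(C_G(U)y)>0$ on a set of positive measure. This function of $(b,y)$ is $\tilde T$-invariant, because $Q$ normalizes $C_G(U)$. It is therefore a positive constant, and $\tilde\nu_b$ is carried by finitely many orbits of $C_G(U)$.
\end{proof}

\subsection{Unipotent invariance}
A measurable map $\alpha$ from $B\times X$ to a $G$-space is called \emph{equivariant} if $\alpha(b,x)=b_1\alpha(Tb,b_1^{-1}x)$ almost surely. Since $b_1$ is independent of $(Tb,b_1^{-1}x)$, the law of an equivariant map is $\mu$-stationary. The following argument is that of Benoist--Quint~\cite{bq1}.

\begin{prop}\label{prop;ratner}
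If $E(b,y)$ is almost surely non-trivial, then Theorem~\textup{\ref{thm;rigidity}(a)} holds. More precisely, there is an equivariant map $\alpha$ with values in the orbit $G\nu_0$ such that $\nu_b=\int\alpha(b,x)\dd\nu_b(x)$, and $x$ lies in the support of $\alpha(b,x)$.
\end{prop}

\begin{proof}
Fix $b$ and drop it from the notation. The group $E(y)$ scales $\varsigma(y)$ by a character $\psi_y$. By (L1), the pair $(E(ey),\psi_{ey})$ is the conjugate of $(E(y),\psi_y)$ by $e$. In particular, this pair is constant along $E(y)y$ within the conull set.

In a flow box for $E$, the measure $\tilde\nu_b$ is an average of restrictions of the measures $\varsigma(y)$. Each $\varsigma(y)$ is an average of measures on cosets $eE(y)$ that transform by $\psi_y$ under right translation. On such a coset, right translations by $E(y)$ are left translations by $E(ey)$. It follows that the conditional measure of $\tilde\nu_b$ given the value $(E',\psi)$ of the pair is scaled by $\psi$ under $E'$. Being a probability measure, it is $E'$-invariant.

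Decompose each of these conditional measures into $E'$-ergodic components. Let $\alpha(b,x)$ be the image under $s(b)$ of the component of $y=s(b)^{-1}x$. The construction is canonical, so $\alpha$ is equivariant by (L2), and $\nu_b=\int\alpha(b,x)\dd\nu_b(x)$.

By Ratner's theorem, each $\alpha(b,x)$ is homogeneous. By her countability theorem~\cite[Theorem~1.1]{ratner}, such measures form countably many $G$-orbits. By ergodicity, $\alpha$ takes values in a single orbit $G\nu_0\cong G/S$. Let $\eta_0$ be its law.
\end{proof}

\section{Simple groups}\label{sec;simple}

We now assume that $G$ is connected, $\fg$ is simple and $U$ is non-trivial, and we prove Theorem~\ref{thm;simple}.

\subsection{Lifting stationary measures}

\begin{lem}\label{lem;lift}
Let $(b,x)\mapsto\fm(b,x)$ be an equivariant map whose values are proper nonzero subalgebras of $\fg$. Suppose that $\Ad(g^{-1})\fm(b,g\Lambda)$ takes only countably many values. Then Theorem~\textup{\ref{thm;simple}(ii)} holds.
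\end{lem}

\begin{proof}
The $\Lambda$-conjugacy class of $\Ad(g^{-1})\fm(b,g\Lambda)$ is an invariant function. So it is almost surely the class of a fixed subalgebra $\fm_0$. Let $\Delta$ be the normalizer of $\fm_0$ in $\Lambda$. It is not Zariski dense, since $\fm_0$ is not an ideal. The pair $(x,\fm(b,x))$ defines an equivariant map to $G/\Delta$ lying over $x$. Its law is a stationary lift of $\nu$.

By Chevalley's theorem, $\Zcl(\Delta)$ is the stabilizer of a line in a representation $V$ of $G$. We obtain an equivariant map to the $G$-orbit of this line. Let $\R v(b,y)$ be its value translated by $s(b)^{-1}$, with $\norm{v(b,y)}=1$. Then
\[
\R v(b,y)=p_n(b)\,\R v(\tilde T^n(b,y))\qquad\text{for all }n.
\]
It suffices to show that this line is almost surely stabilized by $U$ and by $\exp(\R\lambda)$.

The event that $v(b,y)$ is $U$-fixed is $\tilde T$-invariant. Suppose it is null. Choose $\eps<c_0$, where $c_0$ is the constant of Proposition~\ref{prop;move} for $V$. Choose a set $\cC$ of measure larger than $1-\eps^2$, lying over a uniform set, on which the relation above holds and the maximum of $\norm{Yv(b,y)}$ over unit vectors $Y\in\fu$ is at least some $r>0$. Resample a point of $\cC'$ at a large $n$. Proposition~\ref{prop;move} produces a point of $\cC$ at which this maximum is at most $\eps_n$, a contradiction.

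So $v(b,y)$ is $U$-fixed. Decompose it into $A$-weight components, using an $M$-invariant norm. Under $\tilde T^n$, the ratio of the norms of two nonzero components, of weights $\chi_1$ and $\chi_2$, is multiplied by $e^{(\chi_2-\chi_1)(\sigma_n(b))}$. Since $\sigma_n/n\to\lambda$, Poincar\'e recurrence forces $\chi_1(\lambda)=\chi_2(\lambda)$. Thus $v(b,y)$ is an eigenvector of $\lambda$.
\end{proof}

Suppose that Proposition~\ref{prop;ratner} applies, and put $\fm(b,x)=\Lie\Stab_G(\alpha(b,x))$. If $\fm=\fg$, then $\nu$ is $G$-invariant. Otherwise Lemma~\ref{lem;lift} applies, by Ratner's countability theorem.

Suppose next that the group $\Stab_G(x)\cap C_G(U)_b$ is not central in $G$ with positive probability, and hence almost surely. Let $\fm(b,x)$ be the Lie algebra of its centralizer. It is proper and contains $\Lie(U_b)$. The centralizer of a subset of $\Lambda$ is the centralizer of a finite subset, so Lemma~\ref{lem;lift} applies again.

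We are left with the following case.
\begin{itemize}
\item[$(*)$] Almost surely, $\tilde\nu_b$ is carried by finitely many orbits of $C_G(U)$, and the stabilizer of $y$ in $C_G(U)$ is central in $G$, hence finite.
\end{itemize}

\begin{lem}\label{lem;neutral}
In case $(*)$, Theorem~\textup{\ref{thm;simple}(iii)} holds. If $G$ is split and $\lambda$ is regular, then almost every $\nu_b$ is uniform on a fixed finite number of points.
\end{lem}

\begin{proof}
Lift the restriction of $\tilde\nu_b$ to $C_G(U)y$ through the finite covering $g\mapsto gy$, and normalize it. This gives a probability measure $\vartheta_{b,y}$ on $C_G(U)$. Let $z_n\in Me^{\sigma_n(b)}$ be the $Z$-component of $p_n(b)$. The map
\[
(b,y,g)\mapsto(\tilde T(b,y),z_1^{-1}gz_1)
\]
preserves the probability measure $\dd\beta(b)\dd\tilde\nu_b(y)\dd\vartheta_{b,y}(g)$. Decompose the matrix $g$ into $A$-weight components. Conjugation by $z_n^{-1}$ multiplies the norm of the component of weight $\chi_1$ by $e^{-\chi_1(\sigma_n(b))}$. By Poincar\'e recurrence, this component vanishes unless $\chi_1(\lambda)=0$. So $\vartheta_{b,y}$ is carried by the centralizer of $\lambda$, which proves (iii).

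In the split regular case, the centralizer of $\lambda$ in $G$ is abelian and contains $Z$. It admits a homomorphism $\log|\cdot|$ with finite kernel onto a vector group. The image $\bar\vartheta$ of $\vartheta_{b,y}$ under this homomorphism is $\tilde T$-invariant, hence constant. On the other hand, $\vartheta_{b,gy}=\vartheta_{b,y}g^{-1}$. So $\bar\vartheta$ is invariant under translation by $\log|g|$ for $\vartheta_{b,y}$-a.e.\ $g$. As $\bar\vartheta$ is a probability measure, $\log|g|=0$.

Thus $\nu_b$ is finitely supported. The invariant function $\nu_b(\{x\})$ is constant, which gives the last claim.
\end{proof}

\subsection{The arithmetic alternative}\label{sec;arithmetic}
The following proposition completes the proof of Theorem~\ref{thm;simple}.

\begin{prop}\label{prop;arithmetic}
Suppose that almost every $\nu_b$ is uniform on a set $\Phi_b$ of $J$ points. Then for every $g\in\Gamma_\mu^+$, the characteristic polynomial of $g^{J!}$ is a limit of characteristic polynomials of elements of $\Lambda$.
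\end{prop}

\begin{proof}
Fix $\ell\ge1$ and $\eps>0$. The conclusion is a closed condition on $g$, so it suffices to prove it on a set of $\mu^{*\ell}$-measure at least $1-5\eps$. We compare two pasts that agree in their first $m$ letters. Choose independently $b$ with law $\beta$, $t$ with density $\varphi$, and words $g$ and $\bar w$ with laws $\mu^{\otimes\ell}$ and $\mu^{\otimes m}$. Put
\[
b^1=\bar wb,\qquad b^2=\bar wgb,\qquad\omega^i=(b^i,t).
\]
Each $\omega^i$ is distributed according to the measure on $\Omega$.

\textsc{Step 1: Good configurations.} For $n\le m$, the cocycle relation gives
\[
\sigma_n(b^1)=\sigma(\bar w,\eta(b))-\sigma(\bar w''_{m-n},\eta(b)),
\]
and the same formula holds for $b^2$ with $\eta(gb)$ in place of $\eta(b)$. By (F2) there is $D$, independent of $m$, such that with probability at least $1-\eps$,
\begin{align}\label{eq;D}
\norm{t_n^1-t_n^2}\le D\qquad\text{for all }n\le m.
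\end{align}

Let $c_0$ be the constant of Proposition~\ref{prop;move} for $\fg$. By Lemma~\ref{lem;weights}(ii) there is $\eps'<\min\{\eps,c_0/3\}$ with the following property: under \eqref{eq;D}, an event of $\Pb_{n,\omega^2}$-probability at most $\eps'$ has $\Pb_{n,\omega^1}$-probability at most $c_0/3$. Choose a uniform set $\cK$ of measure larger than $1-\eps'^2$ on which $\Phi$ is continuous and $\Phi_b=w_n(b)\Phi_{T^nb}$ for all $n$. Let $\cK'$ be as in Lemma~\ref{lem;doob}. We call the configuration \emph{good} if $\omega^1,\omega^2\in\cK'$ and \eqref{eq;D} holds. This has probability at least $1-5\eps$.

\textsc{Step 2: The drift.} We claim the following. Let $\rho>0$ be small and $m$ large. Then for every good configuration and every $x^2\in\Phi_{b^2}$, there are $x^1\in\Phi_{b^1}$ and $v\in\fg$ with
\begin{align}\label{eq;close}
x^2=\exp(v)x^1,\qquad\sr^{\omega^1}_m(v)<\rho.
\end{align}

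By compactness there is $r>0$ such that, over $\cK$, the relations $x,\exp(v)x\in\Phi_b$ and $\norm v\le r$ imply $v=0$. By uniform continuity of $\Phi$, we can write $x^2=\exp(v)x^1$ with $x^1\in\Phi_{b^1}$ and $v\to0$ as $m\to\infty$. Suppose that \eqref{eq;close} fails for a sequence of good configurations with $m\to\infty$. Let $n\le m$ be the first index with $\sr_n^{\omega^1}(v)\ge\rho$. By \eqref{eq;steps}, $n\to\infty$ and $\sr^{\omega^1}_n(v)\le C\rho$.

By the choice of $\eps'$, the set $\cE$ of Proposition~\ref{prop;move} for $\omega^1$ and $v$ contains a word $w$ with $\omega^1_w,\omega^2_w\in\cK$. The first $n$ letters of $b^1$ and $b^2$ agree, so $h_w$ is the same element for both. We obtain points $h_wx^i\in\Phi_{b^i_w}$ that differ by $\exp(h_wv)$, where $\rho/C\le\norm{h_wv}\le C\rho$.

The sequences $b^1_w$ and $b^2_w$ also agree in their first $n$ letters. So along a subsequence they have a common limit $b_\infty$. In the limit, two points of $\Phi_{b_\infty}$ differ by the exponential of a nonzero vector of norm at most $C\rho$. For $C\rho\le r$ this is a contradiction.

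\textsc{Step 3: Lattice elements.} Fix a good configuration and put $\tau=-t_m^1$. For $x\in\Phi_b$, apply \eqref{eq;close} to $x^2=\bar wgx$ and multiply by $\bar w^{-1}$. We obtain $\pi(x)\in\Phi_b$ and $v_x\in\fg$ with
\[
gx=\exp(v_x)\pi(x),\qquad\norm{v_x}_\tau<\rho.
\]

Endow $\R^d$ with its norm $\norm\cdot_\tau$. The operator norms of $g$ and $g^{-1}$ are bounded independently of $\tau$. The operator norm of the matrix $v_x$ is at most $C\rho$, because
\[
e^\tau l\,v_x\,\xi=\bigl(\Ad(e^\tau l)v_x\bigr)\,e^\tau l\,\xi\qquad(\xi\in\R^d,\ l\in O).
\]
Choose $x\in\Phi_b$ periodic under $\pi$, so that $\pi^{J!}(x)=x$. Iterating, we get $g^{J!}x=hx$, where $h-I$ has operator norm at most $C\rho$. So $h^{-1}g^{J!}$ fixes $x$ and is conjugate to an element of $\Lambda$.

Every norm on $\R^d$ is within a factor $\sqrt d$ of a Euclidean one. Hence the characteristic polynomials of $h^{-1}g^{J!}$ and $g^{J!}$ differ by at most $C\rho$, with $C$ independent of $\tau$ and $\rho$. For each small $\rho$, this estimate holds on a set of $g$ of measure at least $1-5\eps$. Letting $\rho\to0$ completes the proof.
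\end{proof}

\section{Uniqueness and equidistribution}\label{sec;applications}

\begin{proof}[Proof of Corollary~\textup{\ref{cor;unique}}]
The centralizer of $\lambda$ contains no nonzero nilpotent element, so $\mu$ is hyperbolic. Let $\nu$ be an ergodic stationary measure and apply Theorem~\ref{thm;simple}. In both cases the elements of $\Lambda$ have integral characteristic polynomials, so (iii$'$) is excluded.

Suppose that (ii) holds, and let $\mathbf M$ be the identity component of $\Zcl(\Delta)$. It is a proper connected $\Q$-subgroup containing a conjugate of $\exp(\R\lambda)U$. We show that $\mathbf M$ is a torus, which contradicts the non-triviality of $U$.

For a division algebra of prime degree, every proper connected $\Q$-subgroup of the norm one group is a torus~\cite{gg}. So let $\Lambda=\SL_d(\Z)$. By the independence of the exponents, the Zariski closure of $\exp(\R\lambda)$ is a maximal torus. Thus $\mathbf M$ has full rank. It has no non-trivial $\Q$-character, because its integral points are Zariski dense.

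The determinant on a proper nonzero invariant subspace of $\Q^d$ would be such a character. Hence $\mathbf M$ acts irreducibly on $\Q^d$, and is reductive. Then $\C^d$ is a sum of pairwise non-isomorphic irreducible modules, which the Galois group permutes transitively. As $d$ is prime, either they are lines or there is only one. In the second case $\mathbf M$ is an irreducible connected subgroup of full rank, so $\mathbf M=\SL_d$, which is excluded. So $\mathbf M$ is a torus.

We conclude that $m_X$ is the only stationary probability measure. By Breiman's law of large numbers~\cite[Chapter~3]{bqbook}, for every $x$ and almost every $b$, every weak* limit of the empirical measures is stationary. It is therefore a multiple of $m_X$. In case (i) the space $X$ is compact, so the limit is $m_X$.
\end{proof}

\appendix

\section{Epimorphic subgroups carry expanding measures}\label{app;epi}

The proof uses Kempf's theory of instability, in the spirit of Sukhanov's description of observable subgroups~\cite{sukhanov}. It shows that only finitely many representations need to be checked.

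\begin{proof}[Proof of Theorem~\textup{\ref{thm;weiss}}]
The Zariski identity component of an epimorphic algebraic subgroup is epimorphic. By~\cite[\S10, Theorem~2]{bb}, it contains an epimorphic algebraic subgroup $A'U'$, where $A'$ is an $\R$-split torus normalizing the unipotent group $U'$. We will find $a\in\Lie(A')$ such that every weight of $A'$ on the $U'$-fixed vectors of every non-trivial irreducible representation of $H^\circ$ is positive on $a$. Then~\cite[Proposition~3.7]{pss} shows that the law of $\exp(a)u$ is $H^\circ$-expanding, when $u$ is uniform on a ball in $U'$.

Let $\mathbf H$ be the simply connected complex group with Lie algebra $\Lie(H)\otimes\C$. Let $\mathbf F=\mathbf A'\mathbf U'$ be its connected subgroup corresponding to $A'U'$. It is epimorphic in $\mathbf H$ by~\cite[Appendix~A]{pss}. Let $\Sigma$ be the finite set of characters of $\mathbf A'$ that occur on $\mathbf U'$-fixed vectors in the fundamental representations of $\mathbf H$.

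No non-empty sum of elements of $\Sigma$ vanishes. Otherwise a tensor product of $\mathbf F$-eigenvectors in fundamental representations would be $\mathbf F$-fixed, hence $\mathbf H$-fixed, and each factor would span an $\mathbf H$-invariant line. As $\Sigma$ is a finite subset of a lattice, it follows that $0$ is not in its convex hull. So some $a\in\Lie(A')$ is positive on $\Sigma$.

Now let $v$ be an $\mathbf F$-eigenvector, with character $\chi_v$, in a non-trivial irreducible representation of $\mathbf H$. Since $\mathbf F$ is epimorphic, $\chi_v\ne0$. So the closure of $\mathbf Hv$ contains $0$. Kempf~\cite[\S3]{kempf} attaches to $v$ a parabolic subgroup $\mathbf P$ with the following two properties.
\begin{itemize}
\item $\mathbf P$ contains the stabilizer of the line $\C v$.
\item For a maximal torus $\mathbf T\leqslant\mathbf P$, let $\xi$ be the point closest to the origin in the convex hull of the $\mathbf T$-weights of $v$. Then $\xi\ne0$, and the roots of $\mathbf P$ are those having non-negative inner product with $\xi$.
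\end{itemize}
Thus $\mathbf F\leqslant\mathbf P$, and we may take $\mathbf T\supset\mathbf A'$. Every $\mathbf T$-weight of $v$ restricts to $\chi_v$ on $\mathbf A'$, hence so does $\xi$.

Choose a Borel subgroup between $\mathbf T$ and $\mathbf P$. Then $\xi$ is a positive combination of those fundamental weights whose highest weight lines are $\mathbf P$-invariant. These lines are fixed pointwise by $\mathbf U'$, so their weights restrict to elements of $\Sigma$. Therefore $\chi_v(a)>0$.
\end{proof}

\end{document}
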